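\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Km}{Km}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exponential density of rational curves on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$K3$ surface, rational curve, elliptic surface, unipotent flow}
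\subjclass{Primary 14J28; Secondary 32G10, 37A17}

\begin{abstract}
By gluing long trees of spheres with small periods, we show that on every complex projective $K3$ surface the rational curves of degree at most $n$ come within $e^{-cn}$ of every point and of every tangent direction. This is best possible apart from the value of $c$. When the Picard rank is at most $19$, the irreducible immersed rational curves in the single linear series $|nL|$ already do so, for every ample $L$ and every large $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The rate of density}

We prove in this paper that the rational curves on any complex projective $K3$ surface $X$ fill it exponentially fast as their degree grows, and no faster.

Fix Riemannian metrics on $X$ and on the first jet space $\PP T_X$ for which the projection does not increase distances. Rational curves are always irreducible and reduced. For a set $\mathcal C$ of curves, let $\rad(\mathcal C)$ be the supremum of the distance from a point of $X$ to their union. Let $\rad^1(\mathcal C)$ be the supremum of the distance from a point of $\PP T_X$ to the set of their tangent lines.

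\begin{thm}\label{THM1}
Let $X$ be a complex projective $K3$ surface, $L$ an ample class, and $\mathcal R_n$ the set of rational curves on $X$ of $L$-degree at most $n$. There are constants $c,C>0$ such that for all sufficiently large $n$,
\[
e^{-Cn}\le \rad(\mathcal R_n)\le \rad^1(\mathcal R_n)\le e^{-cn}.
\]
\end{thm}

The starting point is the work of Chen and Lewis \cite{C-L}. They proved that the rational curves in the series $|nL|$, $n\ge1$, have dense union when $(X,L)$ lies outside a subset of the first Baire category in moduli. They proved the same for the tangent lines of elliptic curves, and they expected rational curves to be dense on every projective $K3$ surface. Theorem \ref{THM1} is the sharp quantitative form of that expectation.

\begin{rem}
Zariski density of rational curves on every complex projective $K3$ surface is a theorem of Chen, Gounelas and Liedtke \cite{CGL}, which completed the work of \cite{B-T}, \cite{BHT} and \cite{L-L}. Using a criterion from \cite{C-L}, Baltes \cite{Ba} obtained density in the usual topology on all elliptic $K3$ surfaces. He also proved that the tangent lines of rational curves on these surfaces are Zariski dense. These results give no rate. The multiplication maps used in \cite{C-L} turn one curve into only polynomially many curves of degree at most $n$, so an exponential rate needs another source of curves.
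\end{rem}

\subsection{Curves in one linear series}

Apart from countably many surfaces, we can also prescribe the class of the curves, as in \cite{C-L}. We call a curve \emph{immersed} if its normalization map is an immersion.

\begin{thm}\label{THM2}
Let $X$ be a complex projective $K3$ surface of Picard rank at most $19$, $L$ an ample class, and $\mathcal I_n$ the set of immersed rational curves in $|nL|$. There are constants $c,C>0$ such that for all sufficiently large $n$,
\[
e^{-Cn}\le \rad(\mathcal I_n)\le \rad^1(\mathcal I_n)\le e^{-cn}.
\]
\end{thm}

In Picard rank $20$ we prove only Theorem \ref{THM1}. Our proof gives no explicit value for $c$.

\subsection{The method}

If $X$ is close to a $K3$ surface $Y$, the smooth rational curves of $Y$ give nearly holomorphic spheres in $X$. Suppose that a tree of such spheres has algebraic total class, and that the holomorphic $2$-form has small period on either side of each edge. Then the tree can be glued to a rational curve. Each neck damps perturbations by a fixed factor. By tuning side branches along a chain of length $k$, we can therefore aim the curve at a given tangent line with error $O(2^{-k})$. Ratner's theorem shows that $X$ is close to a convenient $Y$ in many different ways, and spheres obtained in these different ways can be combined to reach the class $nL$.

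Several of the ideas are borrowed. The use of Ratner's theorem on period domains, with its three kinds of orbit closure, is due to Verbitsky \cite{V1,V2}. It has been applied to hyperbolicity in \cite{KLV} and to the Oka property in \cite{X-Z}, where surfaces of tridegree $(2,2,2)$ also appear. Fiberwise multiplication comes from \cite{B-T,C-L}. Opening nodes with prescribed fluxes is in the spirit of Traizet \cite{T}, and the aiming argument is a version of the blender of Bonatti and D\'{\i}az \cite{B-D}.

Section \ref{SEC2} contains the gluing construction. We prove the upper bound of Theorem \ref{THM2} in Section \ref{SEC3}. Section \ref{SEC4} treats Picard rank $20$ and the lower bounds.

\section{Trees of rational curves}\label{SEC2}

\subsection{Models}

A \emph{symplectic form} on a smooth $4$-manifold will mean a closed complex $2$-form $\Omega$ with $\Omega\wedge\Omega=0$ and $\Omega\wedge\overline\Omega$ nowhere zero. It is holomorphic for a unique complex structure, and an immersed real surface is a complex curve exactly when $\Omega$ vanishes on it. The \emph{period} of a $2$-cycle is
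\[
\per(\beta)=-\frac1{2\pi\sqrt{-1}}\int_\beta\Omega .
\]
A \emph{Darboux chart} is a local biholomorphism from a bidisc that pulls $\Omega$ back to $dy\wedge dx$.

Call a nonzero meromorphic $1$-form on $\PP^1$ \emph{real} if its poles are simple with real residues. A \emph{model} consists of a symplectic surface $(U,\Omega_0)$, smooth rational curves $R_0,R_1,R_2\subset U$, distinct points $p_0,\dots,p_6$ through which all three curves pass with distinct tangents, and a further point $q\in R_0$. We require:
\begin{itemize}
\item[(G1)] on $R_0$ and $R_1$, no real form with poles in $\{p_2,p_3,p_4\}$ vanishes at $p_0$ or at $p_1$;
\item[(G2)] on $R_0$, no real form with poles in $\{p_2,\dots,p_6\}$ has a multiple zero at $q$.
\end{itemize}
Let $w$ be an affine coordinate with its pole at the point of vanishing. Then the conditions say that the three points $w(p_j)\in\C$, respectively the five points $(w(p_j),w(p_j)^2)\in\C^2$, are affinely independent over $\R$. So they are open, and for given $q$ they hold for a dense set of positions of the $p_j$.

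A \emph{port} is one of the pairs $(R_i,p_j)$ or $(R_0,q)$. Fix disjoint closed Darboux coordinate balls about the eight points. Inside them, fix for each port a centered Darboux chart $\{|x|\le2,\ |y|\le r_0\}$ in which the curve is $y=0$. The radius $2$ is arranged by a substitution $(x,y)\mapsto(ax,y/a)$.

We consider symplectic forms $\Omega$ on $U$ that equal $\Omega_0$ on the eight balls, and we put $\eps=\|\Omega-\Omega_0\|_{C^4}$. Periods are taken with respect to $\Omega$, so $\per(R_i)=O(\eps)$. In this section, constants depend only on the model unless we say otherwise.

\subsection{Spheres and necks}

Let $\HH^+$ be the Banach space of bounded holomorphic functions on $|x|<1$. Let $\HH^-$ be that of bounded holomorphic functions on $|x|>1/4$ vanishing at $\infty$. For $g\in\HH^-$, let $\res g$ be the coefficient of $1/x$. Fix a smooth function $\chi(x)$ equal to $0$ for $|x|\le1/3$ and to $1$ for $|x|\ge1/2$.

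\begin{lem}\label{LEMSPHERE}
Let $R$ be one of the $R_i$. Suppose that $\eps$ is small and that a small $g_j\in\HH^-$ is given at each port $j$ of $R$. There are $(f_j)=\Phi(g,\Omega)$, with $f_j\in\HH^+$, and a sphere $C^1$-close to $R$ with the following properties.
\begin{enumerate}
\item Over the disc $|x|<1$ of the port $j$, the sphere is the graph of $f_j+\chi g_j$.
\item If $\per(R)+\sum\res g_j=0$, the sphere is a complex curve away from the discs $|x|\le1/2$.
\item $\Phi$ is of class $C^2$ and $\Phi(0,\Omega_0)=0$. If $\sum\res g_j=0$ and $f=D_g\Phi(0,\Omega_0)g$, then the forms $(f_j+g_j)\,dx$ extend to one holomorphic $1$-form on $R$ minus those discs.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth tubular neighborhood of $R$ that is given by the charts over the discs $|x|\le 3/2$. A small $C^{1,1/2}$ section $h$ of the normal bundle gives a map $u_h:R\to U$. Fix a $2$-form $\nu$ on $R$ with nonzero integral, supported away from the discs. Consider the equation
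\begin{equation}\label{E1}
u_h^*\Omega=\sum_j d(\chi g_j\,dx)+s\nu
\end{equation}
for $h$ and $s\in\C$, in the space of $2$-forms of H\"older class $C^{0,1/2}$. Here $d(\chi g_j\,dx)$ is supported in $1/3\le|x|\le1/2$.

Contraction with $\Omega_0$ identifies the normal bundle with $K_R$, and the linearization of the left side at $(0,\Omega_0)$ is $\bar\partial$ on $(1,0)$-forms. As $R\cong\PP^1$, this is an isomorphism onto the forms of integral zero. The implicit function theorem therefore solves \eqref{E1}, with $C^2$ dependence on $(g,\Omega)$.

On the disc of the port $j$, \eqref{E1} says that $f_j=h-\chi g_j$ is holomorphic. Integration over $R$ shows that $s=0$ under the hypothesis of (2). The last assertion is the linearized equation.
\end{proof}

\begin{lem}\label{LEMNECK}
Let $(x,y)$ and $(x',y')$ be Darboux charts on a symplectic surface. Let $f_0,f_0'\in\HH^+$ have graphs that are relatively compact in these charts and meet transversely at a point $o$ with $|x(o)|,|x'(o)|<1/8$. There is a holomorphic map $(f,f',t)\mapsto(g,g')\in\HH^-\times\HH^-$, defined near $(f_0,f_0',0)$, with the following properties.
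\begin{enumerate}
\item $\res g=t$ and $\res g'=-t$.
\item At $t=0$ we have $g=g'=0$, $\partial_tg=1/(x-\xi)$ and $\partial_tg'=-1/(x'-\xi')$. Here $x=\xi$, $x'=\xi'$ is the intersection of the graphs of $f$ and $f'$ near $o$.
\item For $t\ne0$, the graphs of $f+g$ and $f'+g'$ over $1/2\le|x|,|x'|<1$ are the two ends of an immersed holomorphic annulus. The annulus factors through a plumbing of thin tubes about the graphs of $f$ and $f'$.
\end{enumerate}
This map depends continuously on the charts.
\end{lem}

\begin{proof}
Write the points of the line bundle $K_{\PP^1}(\infty)$, of degree $-1$, as $w\,dx$. Over $|x|<1$, map a thin tube about its zero section $E$ to the surface by $y=f(x)+w$. Do the same with primes, and identify the two tubes where they overlap near $o$. In the resulting surface, $E$ and $E'$ are $(-1)$-curves meeting transversely once. Contract $E'$ by the map $(x',w')\mapsto(w',x'w')$. Then $E$ becomes a smooth rational curve $Z_0$ with trivial normal bundle $K_{\PP^1}(\infty+\xi)$.

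By Kodaira's theorem \cite{Ko}, $Z_0$ moves in a one-parameter family of disjoint curves $Z_t$. The family depends holomorphically on $(f,f')$. Indeed, the contracted surface consists of two open subsets of $\C^2$, glued near a circle of $Z_0$ by a map that is holomorphic in $(f,f')$. The linearized matching equation for two holomorphic discs is the \v{C}ech differential of the tangent bundle along $Z_0$. That bundle has splitting type $(2,0)$, so the differential is onto and the implicit function theorem applies. This also gives continuity in the charts.

Over $|x|\ge1/4$, the curve $Z_t$ is a graph $w=g(x)$ with $g\in\HH^-$. Since $dx/(x-\xi)$ generates the normal bundle, we can take $t=\res g$ as the parameter, and then $\partial_tg=1/(x-\xi)$ at $t=0$.

In the coordinates $(w',x'w')$, the curve $Z_0$ passes through the origin with slope $\xi'$. So, near the origin, $Z_t$ meets each line through the origin of slope $|x'|\ge1/4$ once and transversely. This defines $g'$.

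For $t\neq0$ the curve $Z_t$ misses the origin and lifts to the plumbing. Removing the discs $|x|\ge1$ and $|x'|\ge1$ leaves the required annulus. Finally, $y\,dx-y'dx'$ is exact near $o$, so Stokes' theorem gives $\res g'=-t$. The formula for $\partial_tg'$ follows by symmetry.
\end{proof}

\subsection{Networks}

A \emph{labelled tree} is a tree, possibly infinite, with vertices labelled by $0,1,2$ and edges labelled by $p_0,\dots,p_6$. Adjacent vertices have different labels, and so do adjacent edges. A vertex $v$ stands for a copy $R_v$ of the curve with its label, and an edge occupies one port at each end. The \emph{class} of a finite tree is $\sum R_v$. We also allow \emph{free edges}, whose outer vertex has been deleted but whose labels are remembered.

A \emph{network} is a labelled tree with the following data, where $\sigma>0$ is small:
\begin{itemize}
\item a \emph{flux} $t_{vw}=-t_{wv}\in\C$ on each edge, with $|t_{vw}|\le\sigma$;
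\item an \emph{input} in $\HH^+$ at the outer end of each free edge;
\item a prescribed $g\in\HH^-$ with $\|g\|\le\sigma$ at each unoccupied port. It is zero unless we say otherwise.
\end{itemize}
A vertex $v$ is \emph{balanced} if $\per(R_v)+\sum_wt_{vw}=0$.

A \emph{solution} assigns a pair $(f,g)$ to each port of each vertex, subject to two rules. At each vertex, $f_v=\Phi(g_v,\Omega)$. Along each edge, the $g$'s are obtained from the $f$'s and the flux by Lemma \ref{LEMNECK}, with $f_0=f_0'=0$. On a free edge the input serves as the missing $f$. Vertices need not be balanced for this definition.

Two networks \emph{agree to depth $k$ at $v$, up to $\theta$}, if their equations at the vertices at distance less than $k$ from $v$ are the same, except that the fluxes, the prescribed $g$'s and the forms $\Omega$ may differ by at most $\theta$.

\begin{lem}\label{LEMNET}
There is $\delta_0>0$ such that the following holds for all small $\sigma$ and $\eps$. A network with inputs of norm less than $\delta_0$ has a unique solution with $\sup\|f\|\le\delta_0$. It is a $C^1$ function of the inputs, and all its $f$ and $g$ are $O(\sigma+\eps)$. If two networks agree to depth $k$ at $v$ up to $\theta$, their solutions $f_v$ differ by $O(2^{-k}+\theta)$.
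\end{lem}

\begin{proof}
On a fixed ball of small radius $\delta_0$, the neck maps have size and Lipschitz constant $O(\sigma)$. Composing them with $\Phi$ gives a self-map of the $\delta_0$-ball in the supremum norm. It has Lipschitz constant at most $1/2$ and values of size $O(\sigma+\eps)$. Its fixed point is the solution.

Let $d_j$ be the largest difference between two solutions within distance $j$ of $v$. Then $d_j\le d_{j+1}/2+O(\theta)$ for $j<k$, and $d_k\le2\delta_0$.
\end{proof}

\subsection{Aiming at a tangent line}

Let $V$ be $\R$ or $\C$. The classes
\[
\beta_1=R_1+R_0,\qquad \beta_2=R_2+R_0,\qquad \beta_3=R_1+R_2+R_0
\]
generate the same group $N_0$ as the $R_i$. Call $\Omega$ \emph{spanning} if the nonnegative real combinations of the $\per(\beta_i)$ form exactly $V$.

Steinitz's lemma \cite{G-S} says that complex numbers of modulus at most $\theta$ with sum zero can be ordered so that all partial sums have modulus at most $2\theta$. Subtracting the mean gives the following form.
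\begin{itemize}
\item[(S)] Complex numbers of modulus at most $\theta$ with sum $a$ can be ordered so that all partial sums lie within $4\theta$ of the segment $[0,a]$.
\end{itemize}

Let $K\ge1$ be an integer, to be fixed below. A \emph{leg} is a finite path, to be attached by an edge to a vertex labelled $0$ or $1$. Its labels, read outward, begin with $K$ copies of $20$ and continue with words $10$, $20$, $120$. Its inner edges are labelled alternately by the first two $p_j$ that differ from the attaching label. The outward flux on each edge is the period of the part beyond that edge, so the vertices of a leg are balanced.

\begin{lem}\label{LEMLEG}
Let $\Omega$ be spanning and let $a\in V$ with $|a|\le1$. There is a leg of period $a+O(\eps)$ whose fluxes lie within $O(K\eps)$ of $[0,a]$ and whose length is bounded in terms of $\Omega$ and $K$. If $a\in\per(N_0)$ and we drop the bound on the length, the period can be made arbitrarily close to $a$.
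\end{lem}

\begin{proof}
Write $a-K\per(\beta_2)$ as a nonnegative combination of the $\per(\beta_i)$ with bounded coefficients. Round the coefficients down and order the words by (S).

For the last assertion, start with integer coefficients of any sign. There is a relation $\sum c_i\per(\beta_i)=0$ with all $c_i>0$. By Dirichlet's theorem, there are arbitrarily large integer vectors arbitrarily close to the ray through $(c_i)$. Add one of these to the coefficients.
\end{proof}

A \emph{comb} is a network with a spine $\dots,v_{-1},v_0,v_1,\dots$ and with all vertices balanced. The spine vertices are labelled alternately $0$ and $1$, and the \emph{root} $v_0$ has label $0$. The spine edges are labelled alternately $p_0$ and $p_1$. The root has legs at $p_2,\dots,p_6$, and the other spine vertices have legs at $p_2,p_3,p_4$. The \emph{root sheet} is the function $f$ at the port $q$ of the root.

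\begin{prop}\label{PROPAIM}
There are $\tau>0$, $\sigma\ge4\tau$, $K$ and $\eps_0>0$, depending only on the model, with the following property. Let $\Omega$ be spanning with $\eps<\eps_0$, and let $z=(\xi,\eta_0,\eta_1)$ satisfy $|\xi|,|\eta_0|,|\eta_1|<\tau^2$. Then there is a comb $T(z)$ whose root sheet satisfies
\[
f(\xi)=\eta_0,\qquad \frac{df}{dx}(\xi)=\eta_1 .
\]
Its fluxes have modulus less than $\sigma$, and its legs have length bounded in terms of $\Omega$. The spine fluxes $t_{v_jv_{j+1}}$ lie within $\tau/100$ of $\tau$. Moreover $t_{v_{-1}v_0}=\per(\beta_*)$ for a class $\beta_*\in N_0$ independent of $z$.
\end{prop}

We view these $z$ as forming an open subset of $\PP T_U$, the \emph{window} of the model. We always take $\eps_0$ so small that the $\per(\beta_i)$ and the error terms in Lemma \ref{LEMLEG} have modulus less than $\tau/100$.

\begin{proof}
We choose a constant $b$, then $\tau$, then $K$, then $\eps_0\le\tau^2$, and we put $\sigma=(b+4)\tau$. \emph{Level $k$} consists of $v_{\pm k}$ and their legs.

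\smallskip
\noindent{\bf Linear algebra.}
Let $\FF_0=\HH^+$ be the space of root sheets, and let $J_0f\in\C^2$ consist of the value and derivative of $f$ at $0$. For $k\ge1$, let $\FF_k=\HH^+\times\HH^+$ be the space of $f$'s at the inward spine ports of $v_{\pm k}$, and let $J_kf=f(0)\in\C^2$.

For $u\in\C^2$, put $g=u_1/x^2$ and $g=u_2/x^2$ at the two outward spine ports of level $k$. Let $D_ku\in\FF_k$ be the image under $D_g\Phi(0,\Omega_0)$. Then $J_kD_k$ is invertible, by Lemma \ref{LEMSPHERE}(3). For $k\geq1$ this is because a form on $\PP^1$ with a single double pole has no zero. For $k=0$ it is because the differential of a rational function of degree $1$ or $2$ has no multiple zero. Put
\[
E_k=D_k(J_kD_k)^{-1},\qquad f^\perp=f-E_kJ_kf\in\ker J_k .
\]

Next, consider real numbers $a=(a_j)$ at the leg ports of level $k$ that sum to zero at each vertex. They form a space of dimension $4$. Let $\lambda_k(a)\in\C^2$ be the result of applying $J_kD_g\Phi(0,\Omega_0)$ to $g_j=a_j/x$. By (G1) and (G2), $\lambda_k$ is a real linear isomorphism. All these data take only finitely many values as $k$ varies.

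\smallskip
\noindent{\bf The induction.}
We construct the levels less than $k$, with two free edges, together with a $1$-Lipschitz map
\[
\phi_k:\{h\in\ker J_k:\|h\|\le\tau^{2/3}\}\to\{u\in\C^2:|u|\le\tau\}
\]
having this property:
\begin{itemize}
\item[$(*)_k$] if the input $f\in\FF_k$ satisfies $J_kf=\phi_k(f^\perp)$, then the root sheet has the jet $z$.
\end{itemize}
For $k=0$ we take $f$ to be the root sheet itself. Its value and derivative at $\xi$ equal $J_0f+O(\tau^2\|f\|)$. Solving a linear equation for $J_0f$ therefore gives $\phi_0$.

Now add level $k$, with legs still to be chosen and with input $\varphi\in\FF_{k+1}$. Let $f(\varphi)\in\FF_k$ be the corresponding part of the solution. It is $O(\sigma)$, so we may define
\[
\Delta(\varphi)=J_kf(\varphi)-\phi_k\bigl(f(\varphi)^\perp\bigr).
\]
By $(*)_k$ and uniqueness of solutions, the root sheet has the jet $z$ whenever $\Delta(\varphi)=0$.

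\smallskip
\noindent{\bf Choice of the legs.}
First attach infinite paths $2020\cdots$ with constant fluxes $a_j$, where $a$ is as above and $\max|a_j|\le b\tau$. Give the new spine edges flux $\tau$ in the direction of increasing index. For $\varphi=0$, Lemma \ref{LEMNECK} gives $g=t/x+O(\sigma^2)$ at each port with outgoing flux $t$. Hence
\[
|\Delta(0)-\lambda_k(a)|\le C_1\tau+O(\sigma^2+\eps),
\]
where $C_1$ does not depend on $b$. Choose $b\ge(C_1+1)\|\lambda_k^{-1}\|$ for all $k$. For small $\tau$, the continuous map $a\mapsto a-\lambda_k^{-1}\Delta(0)$ preserves the convex set $\max|a_j|\le b\tau$. By Brouwer's theorem, some $a$ gives $\Delta(0)=0$.

Replace the infinite paths by legs of periods $a_j+O(\eps)$, and let balancing determine the new spine fluxes. When $k=0$, first put $t_{v_{-1}v_0}=\per(\beta_*)$, where $\beta_*$ is the class of a fixed leg of period $\tau+O(\eps)$. At each vertex, aim the last leg at the value that would make the new spine flux exactly $\tau$. The new spine fluxes are then $\tau+O(\eps)$, and these errors do not accumulate.

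The networks before and after this replacement agree to depth $K$ at $v_{\pm k}$, up to $O(K\eps)$. So now $\Delta(0)=O(2^{-K}+K\eps)$. Choose $K$ and $\eps_0$ to make $|\Delta(0)|\le\tau^3$.

\smallskip
\noindent{\bf Construction of $\phi_{k+1}$.}
Let $\|\varphi\|\le2\tau^{2/3}$, and differentiate the solution in a direction $\dot\varphi$ of norm $1$. Since the neck maps have derivative $O(\tau)$, all $\dot f$ are $O(\tau)$. So $\dot g=O(\tau^2)$ except on the two free edges.

In Lemma \ref{LEMNECK}, the derivative of the intersection point with respect to the second function, at $(0,0)$, is a nonzero multiple of evaluation at $0$. On each free edge, $\dot g$ is therefore a fixed nonzero multiple of $\tau\dot\varphi(0)/x^2$, up to $O(\tau^{5/3})$. Thus
\[
Df(\varphi)\dot\varphi=\tau D_kc_kJ_{k+1}\dot\varphi+O(\tau^{5/3}),
\]
where $c_k$ is one of finitely many invertible diagonal matrices.

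In particular $f(\varphi)^\perp$ has Lipschitz constant $O(\tau^{5/3})$. It follows that
\[
(\tau J_kD_kc_k)^{-1}\Delta(\varphi)=J_{k+1}\varphi-\psi(\varphi),
\]
where $\psi(0)=O(\tau^2)$ and $\psi$ has Lipschitz constant $O(\tau^{2/3})$. For $h\in\ker J_{k+1}$ with $\|h\|\le\tau^{2/3}$, the map $u\mapsto\psi(E_{k+1}u+h)$ is a contraction of the ball $|u|\le\tau$. Let $\phi_{k+1}(h)$ be its fixed point. For small $\tau$ this is $1$-Lipschitz in $h$, and $(*)_{k+1}$ holds.

Let $T(z)$ be the union of all levels. The levels less than $k$, with input $E_k\phi_k(0)$, have a root sheet with jet $z$. By Lemma \ref{LEMNET}, these sheets converge to the root sheet of $T(z)$.
\end{proof}

For even $k\geq2$, let $T_k(z)$ consist of the levels at most $k$. By balancing, the outward fluxes on its two free edges are the periods of classes $\beta^\pm\in N_0$ with
\begin{equation}\label{E2}
\beta^++\beta^-+[T_k(z)]=0,\qquad |\beta^\pm|\le C(\Omega)k,\qquad |\per(\beta^\pm)\mp\tau|\le\tau/100 .
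\end{equation}

\section{Proof of the upper bound in Theorem \ref{THM2}}\label{SEC3}

\subsection{Models in a $K3$ surface}

Let $X$ have Picard rank at most $19$. For the standard theory of $K3$ surfaces we refer to \cite{H}. Put $\Lambda=H^2(X,\Z)=H_2(X,\Z)$. Let $P$ be the plane spanned by the real and imaginary parts of the holomorphic form $\Omega_X$, and let $H=P^\perp=H^{1,1}(X,\R)$. The group $P\cap\Lambda$ has rank $0$ or $1$. Let $M$ be its orthogonal complement in $\Lambda$.

After rescaling $\Omega_X$, the space $V=\per(M_\R)$ is $\C$ in the first case and $\R$ in the second. The kernel of $\per$ on $M_\R$ is $H$. Since $P\cap M=0$, no nonzero real linear form on $V$ takes rational values on $\per(M)$. By Kronecker's theorem,
\begin{equation}\label{E3}
\per(M')\text{ is dense in }V\text{ for every }M'\subset M\text{ of finite index.}
\end{equation}

Let $\LL$ be the set of isotropic classes in $H$ whose orthogonal projection to $\Pic(X)_\R$ is ample. It is open in the light cone and disjoint from $\Pic(X)_\R$.

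An \emph{immersed model} is a model with a spanning form $\Omega$, with $\eps<\eps_0$, and with a local diffeomorphism $\iota:U\to X$. We require $\iota^*\Omega_X=\mu\Omega$ for some $\mu>0$, and $\iota_*R_i\in M$. It is \emph{directed into} a cone $\OO\subset M_\R$ if the $\per(R_i)$ are nonzero and the class in $X$ of every finite labelled tree with at least two vertices lies in $\OO$.

\begin{prop}\label{PROPMODEL}
There is a generating set $\Sigma$ of $M$ with the following property. Let $\OO\subset M_\R$ be an open convex cone meeting $\LL$, and let $s\in\Sigma$ and $d\ge1$. Then $\PP T_X$ is covered by the images of the windows of finitely many immersed models, all directed into $\OO$ and satisfying $\iota_*R_0\equiv s\pmod{dM}$.
\end{prop}

Together with Proposition \ref{PROPAIM}, this lets us aim a comb at any tangent line of $X$. We prove it first and then show how to close up the comb.

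\subsection{Dynamics of the period}

Let $G$ be the identity component of $SO(M_\R)$, acting trivially on $M^\perp$. Let $\Gamma\subset G$ be the stabilizer of $\Lambda$, and let $\Gamma(d)$ be its subgroup acting trivially on $M/dM$.

We use Ratner's orbit closure theorem \cite{R} in the form given by \cite[Proposition 3.2]{Sh}: if a unipotent one-parameter subgroup $\{u_r\}\subset G$ lies in no proper algebraic $\Q$-subgroup of $SO(M_\Q)$, then $\Gamma(d)\{u_r\}$ is dense in $G$. The next lemma adds a direction at infinity to the argument of \cite{V2}.

\begin{lem}\label{LEMRATNER}
For a dense set of $\ell\in\LL$ the following holds. Let $\gamma_0\in\Gamma$, and let $g_0$ lie in the closure of an open set $G'\subset G$. Then there are $g_j\in G'$, $\gamma_j\in\gamma_0\Gamma(d)$ and $r_j\in\R$ such that $g_j\to g_0$, $\gamma_j\Omega_X=g_j\Omega_X$, and
\begin{equation}\label{E4}
r_j^{-2}\gamma_j^{-1}y_j\to(y\cdot g_0\ell)\,\ell\quad\text{whenever }y_j\to y\text{ in }\Lambda_\R .
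\end{equation}
\end{lem}

\begin{proof}
Write $M_\R=H\oplus Q_0$ with $Q_0\subset P$. Then
\[
\mathfrak{so}(M_\R)=\mathfrak{so}(H)\oplus(H\otimes Q_0)\oplus\mathfrak{so}(Q_0).
\]
A subalgebra containing $\mathfrak{so}(H)$ is an $\mathfrak{so}(H)$-submodule. So its derived algebra is $\mathfrak{so}(H\oplus Q)$ for a subspace $Q\subset Q_0$. If the subalgebra is rational, so is the orthogonal complement of $H\oplus Q$ in $M_\R$. This complement lies in $P$, so it is zero. Hence no proper rational subalgebra contains $\mathfrak{so}(H)$.

Consider the pairs $(\ell,w)$ in $H$ with $\ell$ in the forward light cone, $w\cdot\ell=0$ and $w^2=-2$. They form a connected real analytic manifold. The operators $\nu(y)=(y\cdot\ell)w-(y\cdot w)\ell$ span $\mathfrak{so}(H)$. By Baire's theorem, for a dense set of pairs $\nu$ lies in no proper rational subalgebra. For such a pair, Ratner's theorem applies to
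\[
u_r(y)=\exp(r\nu)y=y+r\nu(y)+r^2(y\cdot\ell)\ell .
\]
A bounded range of $r$ contributes a nowhere dense subset of $G$. So we can choose $g_j=\gamma_ju_{r_j}\in G'$ tending to $g_0$ with $|r_j|\to\infty$. Now $u_r$ fixes $\Omega_X$ and $\gamma_j^{-1}=u_{r_j}g_j^{-1}$, which gives the assertions.
\end{proof}

\subsection{A surface with three elliptic fibrations}

Let $N$ be the lattice with basis $F_1,F_2,F_3,O,e$, where $e$ is orthogonal to the other four vectors and
\[
F_i^2=0,\quad F_iF_j=2\ (i\ne j),\quad F_iO=1,\quad O^2=-2,\quad e^2=-4 .
\]
Put $w_j=F_j-2O-5F_1$. Then $N$ is the orthogonal sum of the hyperbolic plane $\langle F_1,O\rangle$ and $N'=\langle w_2,w_3,e\rangle$, and
\begin{equation}\label{E5}
-(aw_2+bw_3+ce)^2=11(a+b)^2+(a-b)^2+4c^2\in4\Z .
\end{equation}

Any primitive vector of $\Lambda$ can be moved into one hyperbolic summand. So $M$ contains the sum of a hyperbolic plane and $E_8(-1)$. An even negative definite lattice of rank at most $4$ embeds primitively in $E_8(-1)$ \cite[Theorem 1.12.4]{N}. We thus obtain a primitive embedding $N\subset M$.

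The group $G$ is transitive on the positive subspaces of $M_\R$ of dimension $\dim Q_0$. Choose $g_0$ so that $g_0Q_0$ is very general in $N^\perp\cap M_\R$. Then $(g_0P)^\perp\cap\Lambda=N$. By surjectivity of the period map, there is a $K3$ surface $Y$, marked by $\Lambda$, with $\Omega_Y=g_0\Omega_X$ and $\Pic(Y)=N$. Changing the signs of the marking and of $\Omega_Y$ if necessary, we may assume that $g_0$ carries the positive cone of $X$ to that of $Y$. Changing the basis of $N$ by a sign and by reflections in roots, we may assume that $F_1$ is nef.

\begin{lem}\label{LEMY}
Each $|F_i|$ is an elliptic fibration $\pi_i$ with irreducible fibers and zero section $O$. The classes $S_{i,m}=O+me+2m^2F_i$ are the multiples of a section $S_{i,1}$ of infinite order. The map $(\pi_1,\pi_2,\pi_3):Y\to(\PP^1)^3$ is an embedding.
\end{lem}

\begin{proof}
By \eqref{E5}, $N'$ has no roots. So $\pi_1$ has irreducible fibers, and $w\mapsto O+w-\frac12w^2F_1$ identifies $N'$ with its group of sections. By \eqref{E5} again, such a section has intersection $-\frac14(2w-w_2)^2-2\ge1$ with $F_2$.

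Suppose that a $(-2)$-curve $C$ has $F_2C<0$. Then $F_1C\ge2$. The reflected class $F_2+(F_2C)C$ is primitive, isotropic and effective, and its intersection with $F_1$ is at most $0$. So it equals $F_1$, and $C=F_2-F_1$. But this class has square $-4$. Hence $F_2$ is nef, and likewise $F_3$. The symmetry of $N$ now gives the first two assertions.

The map $(\pi_1,\pi_2)$ is finite of degree $2$. The map $\pi_3$ does not factor through it, since $F_3\notin\langle F_1,F_2\rangle$. So $Y$ is the normalization of a surface of tridegree $(2,2,2)$. Both surfaces have trivial dualizing sheaf, so the conductor is trivial and they are isomorphic (compare \cite[\S4]{X-Z}).
\end{proof}

\subsection{Proof of Proposition \ref{PROPMODEL}}

\noindent{\bf The generating set.}
Take $\Sigma=\Gamma O$. For $w\in M$ orthogonal to $F_1$ and $O$, the Eichler transvection defined by $F_1$ and $w$ lies in $\Gamma$. It sends $O$ to $O_w=O+w-\frac12w^2F_1$. We have
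\[
O_w+O_{w'}-O_{w+w'}-O=(w\cdot w')F_1,
\]
and $w\cdot w'=1$ occurs in $E_8(-1)$. So the span of $\Sigma$ contains $O$, $F_1$ and every $w$, and it equals $M$.

\smallskip
\noindent{\bf Models in $Y$.}
Locally over the smooth fibers of $\pi_i$, write $S_{i,1}$ in coordinates $\vartheta\in\R^2/\Z^2$ relative to the period lattice, as in \cite[\S3]{C-L}. The sections with constant coordinates are holomorphic, so $d\vartheta$ has rank $0$ or $2$ at each point.

If $d\vartheta$ vanished identically, the monodromy would fix $\vartheta$. Since $b_1(Y)=0$, the monodromy fixes no nonzero vector of $\R^2$, and hence fixes only torsion points of $\R^2/\Z^2$. This would make $S_{i,1}$ torsion. So $\vartheta$ is a local diffeomorphism on a nonempty open set. The points where $\vartheta$ is rational are dense in that set. Over such a point, $S_{i,m}$ meets $O$ transversely for all sufficiently divisible $m\neq0$.

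Given $q\in O$, choose seven such points $p_j\in O\setminus\{q\}$ in the general position required by (G1) and (G2). Since this is open in $q$, finitely many choices serve all $q$ and $i$. Take $m$ sufficiently divisible for all of them. For each $q$ and $i$ we obtain a model with
\[
(R_0,R_1,R_2)=(O,S_{i,m},S_{i,-m}),\qquad \Omega_0=\Omega_Y .
\]
Here $U$ is a relatively compact neighborhood of these curves in the smooth locus $Y_i^\circ$ of $\pi_i$. For each $i$, keep finitely many of these models whose windows cover the set of tangent lines of $O$.

By Lemma \ref{LEMY}, $\PP T_Y$ is the union of three compact sets $Z_i$ such that $d\pi_i$ is nonzero on the lines in $Z_i$. The space $Y_i^\circ$ is a family of connected commutative Lie groups. Multiplication $[\mu]$ by a positive integer is a local biholomorphism of $Y_i^\circ$, with $[\mu]^*\Omega_Y=\mu\Omega_Y$.

The lines in $Z_i$ are tangent to local sections $\exp\zeta$, where the $1$-jets of the $\zeta$ are bounded. As $\mu\to\infty$, the tangent lines of $\exp(\zeta/\mu)$ approach those of $O$ uniformly. So we can fix $\mu\ge3$ such that the images of our windows under the maps $[\mu]$ cover $\PP T_Y$.

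\smallskip
\noindent{\bf Moving $X$ close to $Y$.}
Choose a linear map $\lambda:N_\R\to V$ with $\lambda(F_1)=\lambda(F_2)=\lambda(F_3)$. We prescribe its values on the classes $[\mu]_*\beta_1,[\mu]_*\beta_2,[\mu]_*\beta_3$ to be
\[
1,\ -1,\ 2\quad\text{if }V=\R,\qquad 1,\ \sqrt{-1},\ -1-\sqrt{-1}\quad\text{if }V=\C .
\]
This is possible for all our models at once, since these classes form a basis of $\langle O,e,F_i\rangle_\R$ given by formulas independent of $i$. The values of $\lambda$ on the three curves of each model, pushed forward by $[\mu]$, are then nonzero.

The map sending $g\in G$ to the periods of $g\Omega_X$ on $N$ takes values in $\operatorname{Hom}(N,V)$ and vanishes at $g_0$. It is a submersion there, because any linear map $N_\R\to g_0Q_0$ extends to an element of $\mathfrak{so}(M_\R)$. Let $G'$ be the preimage of a small open cone about $\lambda$. Apply Lemma \ref{LEMRATNER} with $\ell\in\OO$ and with $\gamma_0^{-1}O=s$.

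Let $Y^{(j)}$ be the small deformation of $Y$ with period $g_j\Omega_X$. Choose K\"ahler classes $\kappa_j$ on $Y^{(j)}$ that tend to a K\"ahler class on $Y$. The class $\gamma_j^{-1}\kappa_j\in H$ has positive square. By \eqref{E4}, its projection to $\Pic(X)_\R$ is ample for large $j$, so it is a K\"ahler class. By the Torelli theorem, $\gamma_j$ is induced by an isomorphism $X\cong Y^{(j)}$.

A smooth trivialization of the deformation turns $[\mu]$ into local diffeomorphisms $\iota:U\to Y^{(j)}\cong X$. The forms $\Omega=\mu^{-1}\iota^*\Omega_X$ tend to $\Omega_0$ in $C^\infty$. The induced holomorphic family of complex structures on $U$ is trivial near each of the eight balls, as these have Stein neighborhoods. In such a trivialization $\Omega=\omega\,dy\wedge dx$ with $\omega\to1$, and replacing $y$ by $\int_0^y\omega\,dy$ restores the Darboux form. After composing $\iota$ with a diffeomorphism tending to the identity, we therefore have $\Omega=\Omega_0$ on the balls.

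For large $j$ we have $\eps<\eps_0$, and the windows still cover. By the choice of $G'$, the form $\Omega$ is spanning and the $\per(R_i)$ are nonzero. Also $\iota_*R_0=\gamma_j^{-1}O\equiv s\pmod{dM}$.

Finally, the class in $Y$ of a finite tree with at least two vertices is the sum, over its edges $vw$, of
\[
\frac{[\mu]_*R_v}{\deg v}+\frac{[\mu]_*R_w}{\deg w}.
\]
The valences are at most $7$, and the two sections have intersection at least $2\mu^2m^2-2\ge16$. So these terms range over a finite subset of the positive cone of $Y$. By \eqref{E4}, $\gamma_j^{-1}$ sends them all into $\OO$ for large $j$.\qed

\subsection{Bridges between models}

In each immersed model, multiply $\Omega_0$, $\Omega$ and the coordinates $y$ by $\mu$, so that $\iota^*\Omega_X=\Omega$. This multiplies the $f$'s, the $g$'s, the fluxes, $\tau$ and $\sigma$ by $\mu$, and otherwise only changes constants. We now take all classes in $M$. The cones $\OO$ will always be disjoint from $\Pic(X)_\R$. Consequently
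\begin{equation}\label{E6}
\text{every finite labelled tree in one model has nonzero period.}
\end{equation}

Let $A$ and $B$ be immersed models. Let $z_A$ and $z_B$ be elements of their windows that map to different lines at the same point of $X$. The root sheets $f_A$ and $f_B$ of $T(z_A)$ and $T(z_B)$ then meet transversely. Lemma \ref{LEMNECK} gives a neck map on closed balls of some radius $r$ about $f_A$ and $f_B$. Extend it to all pairs of sheets by radial retraction onto these balls. Its size and Lipschitz constant are $O(|t|)$.

We fix a large even $k$ and a small $\delta>0$, depending only on these data. We take $\delta<\tau/100$ for both models; the other requirements appear in the proof of the next lemma.

An \emph{assembly} is a finite tree with fluxes, made from labelled trees in immersed models by joining some ports $q$ in pairs by extra edges, called \emph{bridges}. We require the following.
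\begin{itemize}
\item The fluxes in each model have modulus less than its $\sigma$.
\item Each bridge, with its data $(z_A,z_B,k,\delta)$, has flux of modulus less than $\delta$.
\item Its ends are the roots of copies of $T_k(z_A)$ and $T_k(z_B)$. These copies meet no other bridge, and their fluxes differ from the original ones by less than $\delta$.
\end{itemize}
Bridges are counted in the balancing condition.

\begin{lem}\label{LEMGLUE}
A balanced assembly without free edges has a solution, which defines a union of immersed rational curves in $X$ whose total class is that of the assembly. If no flux vanishes, this is a single immersed rational curve.
\end{lem}

\begin{proof}
Use the extended neck maps on the bridges. If each $\delta$ is small, they have size at most $\sigma$, and the map in the proof of Lemma \ref{LEMNET} is still a contraction with constant $1/2$. This gives a solution. On each labelled tree, it is the solution of a network with prescribed $g=O(\delta)$ at the ends of the bridges.

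By Lemma \ref{LEMNET}, the sheets at the ends of a bridge lie within $O(2^{-k}+\delta)$ of $f_A$ and $f_B$. We choose $k$ and $\delta$ to make this less than $r/2$. Then the retractions do nothing, and every edge of nonzero flux has the annulus of Lemma \ref{LEMNECK}.

Remove the discs $|x|\le1/2$ from the spheres of Lemma \ref{LEMSPHERE} at the ends of these edges, and insert the annuli. At all other ports $g=0$. By balancing, we obtain holomorphic immersions of spheres, and only one sphere if no flux vanishes. Each surgery takes place in a contractible plumbing, so the class is unchanged. Finally, an immersion of $\PP^1$ is birational onto its image, since $\PP^1$ has no nontrivial unramified cover.
\end{proof}

\subsection{Closing up}

A \emph{branch} is a balanced assembly with one free edge and no zero flux. The flux entering through its free edge is the period of its class. By \eqref{E6}, a leg with fluxes less than $\sigma$ is a branch.

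A \emph{block} for an immersed model $A$ is one of the paths $10$, $20$, $120$, or the path $2010$ with two branches attached to the vertex labelled $1$. Its period must have modulus less than $\tau/20$. When blocks are concatenated, we label the edges of the path alternately by $p_5$ and $p_6$, leaving the other labels for attachments.

A \emph{supply} for $A$ is a finite set of blocks, including the first three, whose classes span a convex cone in $M_\R$ with $L$ in its interior. These classes generate a subgroup $M_A\supset N_0$ of finite index in $M$.

\begin{lem}\label{LEMCLOSE}
Given a supply for $A$, there is a constant $C$ with the following property. Let $\beta\in M_A$ have period within $\tau/50$ of $\tau$ or of $-\tau$. If $nL\in M_A$ and $n\ge C(1+|\beta|)$, there is a branch of class $\beta+nL$ that can be attached at either end of a comb $T_k(z)$, for any even $k$.
\end{lem}

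\begin{proof}
Fix a leg with period within $\tau/100$ of $\pm\tau$, as appropriate. Subtract its class from $\beta+nL$ and call the result $y$. Let $b_j$ be the classes of the blocks.

The elements of $M_A$ of the form $\sum c_jb_j$ with $0\le c_j\le1$ are finite in number. So they are integer combinations of the $b_j$ with coefficients at least $-D$, for some integer $D$. If $C$ is large, $y-D\sum b_j$ is a nonnegative real combination of the $b_j$. Taking integer and fractional parts shows that $y$ is a nonnegative integer combination.

Concatenate these blocks in the order given by (S), and end with the leg. Since $|\per(y)|<\tau/20$, the fluxes along the path lie within $\tau/2$ of $\pm\tau$. They are therefore nonzero and less than $\sigma$ in modulus.
\end{proof}

\begin{prop}\label{PROPSUPPLY}
Every immersed model $A$ satisfying \eqref{E6} has a supply with $M_A=M$.
\end{prop}

\begin{proof}
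Fix $z_A$ in the window of $A$. Each application of Proposition \ref{PROPMODEL} gives a model $B$ and a different line $z_B$ at the same point of $X$. Let $k$ and $\delta$ be the associated constants.

A \emph{cap} is obtained by attaching to $T_k(z_B)$ two branches whose periods are within $\delta/4$ of the original outward fluxes. We adjust the spine fluxes so that all vertices but the root are balanced. The total class $\alpha$ then has $|\per(\alpha)|<\delta/2$, and we require $\per(\alpha)\ne0$.

A cap gives a block as follows. By \eqref{E2} and Lemma \ref{LEMLEG}, we can close the negative end of $T_k(z_A)$ by a fixed leg whose period is within $\delta/4$ of the outward flux. Join the root to the root of the cap by a bridge, and adjust the fluxes to balance. The result is a branch whose period is within $\tau/50$ of $-\tau$. Attach it to the path $2010$, together with a fixed leg of period within $\tau/100$ of $\tau$. This block has class $\alpha+\alpha_0$, where $\alpha_0$ lies in the group $N_0$ of $A$ and does not depend on the cap.

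\smallskip
\noindent{\bf Existence of a supply.}
As the Picard rank is at most $19$, there is $w\in H$ orthogonal to $\Pic(X)$ with $w^2=-L^2$. Then $L\pm w\in\LL$. Let $\xi$ be a linear form on $M_\R$ that is nonnegative on $\LL$ and on $\beta_1,\beta_2,\beta_3$, and suppose that $\xi(L)\le0$.

Then $\xi(L\pm w)=0$, so $\xi$ has local minima on the light cone at both points. It vanishes on the two tangent hyperplanes, hence on $H$. Thus $\xi$ factors through $\per$, and the spanning condition gives $\xi=0$. It follows that $L$ is interior to the cone spanned by the $\beta_i$ and finitely many $\ell_j\in\LL$. This remains true if each $\ell_j$ is replaced by any vector in some open cone $\OO_j'$ about it.

For each $j$, take $B$ directed into a smaller cone $\OO_j$ about $\ell_j$, with closure in $\OO_j'\cup\{0\}$. Close both ends of $T_k(z_B)$ by legs whose periods tend to the outward fluxes. By \eqref{E6} we obtain caps of classes $\alpha\in\OO_j$ whose periods are nonzero and tend to zero. Hence $|\alpha|\to\infty$, and eventually $\alpha+\alpha_0\in\OO_j'$. These blocks and the three paths form a supply.

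\smallskip
\noindent{\bf Enlarging the group.}
Choose $d\geq1$ with $dM\subset M_A$, and let $s\in\Sigma$. Take $B$ with $R_0\equiv s\pmod{dM}$. By the preceding step, $B$ has a supply. By \eqref{E3}, there is $\alpha\in R_0+dM_B$ with $0<|\per(\alpha)|<\delta/4$.

Let $\beta^\pm$ be the classes \eqref{E2} for $T_k(z_B)$. For large $n$ with $nL\in dM_B$, Lemma \ref{LEMCLOSE} gives branches of classes $\beta^++\alpha+nL$ and $\beta^-+nL$. They form a cap of class $\alpha+2nL$. The resulting block for $A$ has class congruent to $s$ modulo $M_A$. Since $\Sigma$ generates $M$, adding finitely many such blocks gives $M_A=M$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{THM2}]
Cover $\PP T_X$ by the windows of finitely many immersed models, and give each a supply with $M_A=M$. Let $z$ lie in one of the windows. Let $n$ be large, and let $k$ be the largest even integer below $c_1n$, where $c_1>0$ is a small constant.

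By \eqref{E2} and Lemma \ref{LEMCLOSE}, there are branches of classes
\[
\beta^++\lfloor n/2\rfloor L\qquad\text{and}\qquad\beta^-+\lceil n/2\rceil L .
\]
As $\per(L)=0$, their periods are exactly the outward fluxes of $T_k(z)$. Attaching them gives a balanced assembly of class $nL$ with no zero flux, in which the fluxes of $T_k(z)$ are unchanged.

Lemma \ref{LEMGLUE} yields a curve in $\mathcal I_n$ that contains the graph of the root sheet. By Lemma \ref{LEMNET}, this sheet is within $O(2^{-k})$ of the root sheet of $T(z)$. So the curve has a tangent line within $O(2^{-k})$ of the image of $z$. All constants are independent of $z$ and $n$.
\end{proof}

We will need one consequence of the proof.

\begin{prop}\label{PROPOPEN}
Suppose that $P\cap\Lambda=0$. Then the upper bound of Theorem \ref{THM1} holds for every sufficiently small deformation $(X',L)$ of $(X,L)$, whatever its Picard rank.
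\end{prop}

\begin{proof}
Here $M=\Lambda$ and $V=\C$, and we keep these for $X'$. The proof above uses finitely many immersed models and blocks. The models deform to $X'$ as in the proof of Proposition \ref{PROPMODEL}.

The covering by windows, the inequality $\eps<\eps_0$ and the bounds on the periods and fluxes in the blocks are open conditions. So is the spanning condition, because $V=\C$. Proposition \ref{PROPAIM} therefore applies on $X'$. At the bridges we keep the old reference combs and sheets. By Lemma \ref{LEMNET} and the continuity in Lemma \ref{LEMNECK}, the proof of Lemma \ref{LEMGLUE} still applies, since it had a margin of $r/2$.

Only the nonvanishing of fluxes may be lost. We used it, once the supplies were constructed, only for irreducibility. So we obtain a union of rational curves of total class $nL$ with the required tangent line.
\end{proof}

\section{Proof of Theorem \ref{THM1}}\label{SEC4}

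\subsection{Picard rank $20$}

The upper bound follows from Section \ref{SEC3} in Picard rank at most $19$. In rank $20$ the periods form a lattice in $\C$, so they cannot be made small. We use isogenies instead.

\begin{lem}\label{LEMDOM}
Let $\phi:X'\dashrightarrow X$ be a dominant rational map of projective $K3$ surfaces. If the upper bound of Theorem \ref{THM1} holds on $X'$, it holds on $X$.
\end{lem}

\begin{proof}
The form $\phi^*\Omega_X$ is a nonzero constant multiple of $\Omega_{X'}$. So, away from a finite set $I$, the map $\phi$ is a local biholomorphism with constant Jacobian. It sends rational curves to rational curves, and multiplies their degrees by at most a constant.

Let $\zeta\in\PP T_X$ lie over $x$, and let $r$ be small. The preimage of the ball of radius $r$ about $x$ has volume at least a constant times $r^4$. It therefore contains a point $x'$ at distance at least $c_2r$ from $I$, for a constant $c_2>0$. Some line at $x'$ is mapped within $O(r)$ of $\zeta$.

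On the ball of radius $c_2r/2$ about $x'$, the first two derivatives of $\phi$ are bounded by a fixed power of $1/r$, by the \L ojasiewicz inequality. So is $(d\phi)^{-1}$, as the Jacobian is constant. Hence the induced map on tangent lines over this ball is $r^{-a}$-Lipschitz for a fixed $a\ge1$. A set of curves on $X'$ with $\rad^1\le r^{a+1}$ is thus mapped to a set with $\rad^1=O(r)$.
\end{proof}

Let $X$ have Picard rank $20$. By the work of Shioda and Inose, there are elliptic curves $E_1,E_2$ and a dominant rational map $\Km(E_1\times E_2)\dashrightarrow X$; see \cite{S-I} and \cite[\S2]{Ma}.

Consider the polarized family of Kummer surfaces of products, over the product of two upper half planes. No nonzero class lies in the period planes of all its members, since $SL_2(\R)^2$ permutes these planes and acts irreducibly on their span. So a very general member has no nonzero rational vector in its period plane. By Proposition \ref{PROPOPEN}, the upper bound holds over a nonempty open subset of the base.

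The pairs $(E_1',E_2')$ with $E_i'$ isogenous to $E_i$ are dense in the base. Choose one in this open set. Isogenies give dominant rational maps
\[
\Km(E_1'\times E_2')\dashrightarrow\Km(E_1\times E_2)\dashrightarrow X,
\]
and Lemma \ref{LEMDOM} gives the upper bound on $X$.

\subsection{The lower bounds}

Embed $X$ in $\PP^m$ by $3L$, and suppose that it is cut out by equations of degree at most $D$. The tuples of $m+1$ binary forms of degree $d$ satisfying these equations form an algebraic subset of $\C^{(m+1)(d+1)}$, defined in degree at most $D$. By B\'ezout's inequality it has at most $D^{(m+1)(d+1)}$ irreducible components. Since $X$ is not uniruled, the tuples without common zero in one component all parametrize the same curve. Hence $\mathcal R_n$ has at most $e^{O(n)}$ elements, and their total area is at most $e^{O(n)}$.

Let $r=\rad(\mathcal R_n)$, which we may assume small. There are at least a constant times $r^{-4}$ disjoint balls of radius $3r$ in $X$. Each contains a ball of radius $r$ centered on one of the curves. By Lelong's inequality, the curve has area at least a constant times $r^2$ in that ball. So $r^{-2}\le e^{O(n)}$.

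This is the lower bound in Theorem \ref{THM1}. Since $\mathcal I_n\subset\mathcal R_{nL^2}$, it also gives the lower bound in Theorem \ref{THM2}. Both theorems are proved.

\section{An open question}

The rational maps used in Picard rank $20$ control the degrees of the curves but not their classes. Our method also leaves a gap between the constants $c$ and $C$.

\begin{q}
Does Theorem \ref{THM2} hold in Picard rank $20$? Does $-\frac1n\log\rad(\mathcal I_n)$ converge, and if so, does the limit depend only on $L^2$?
\end{q}

\end{document}
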